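\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Res{\mathop{\rm Res}}
\def\ord{\mathop{\rm ord}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Li{\mathop{\rm Li}\nolimits}
\def\diag{\mathop{\rm diag}\nolimits}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\hT{\widehat{\Theta}}
\def\one{\mathbf{1}}

\title{Voros Coefficients for $q$-Hypergeometric Integrals of Arbitrary Dimension and the Topological Recursion\\
{\Large --- With Applications to Hyperbolic 3-Manifolds and Quivers ---}}
\author{Claude}
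\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the integral of a Gaussian times any number of quantum dilogarithms, restricted to a generic line of rational slope in its parameter space. We prove that, for generic framing, its stationary phase expansion is given to all orders by the non-perturbative topological recursion on its critical curve. The dimension of the integral and the genus of the curve are arbitrary. In particular, its Voros coefficients are differences of non-perturbative free energies.

As an application we compute the perturbative Chern--Simons invariants of one-cusped hyperbolic 3-manifolds along their deformation curves. They are obtained from the curve itself when it satisfies an explicit transversality condition, and in all cases as a limit over deformations of the curve. This establishes a form of the conjectures of Dijkgraaf--Fuji--Manabe and Borot--Eynard. We also prove the conjecture of Larragu\'ivel--Noshchenko--Panfil--Su{\l}kowski on quiver generating series for all symmetric quivers, with generic parameters and framing.
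\end{abstract}

\tableofcontents

\section{Introduction}

A Voros coefficient is an integral, between two singular points, of the higher order part of the logarithmic derivative of a WKB solution. Iwaki, Koike and Takei \cite{IKT1,IKT2} found that for the Gauss hypergeometric equation and its confluent forms it equals a difference of two values of the free energy of the Eynard--Orantin topological recursion \cite{EO}. The recursion uses only the classical spectral curve, so for these equations classical data determine all quantum corrections.

The functions treated in \cite{IKT1,IKT2} are one-dimensional integrals, and their spectral curves are rational. Much of the interest in quantization by topological recursion came from $q$-hypergeometric integrals of higher dimension. The main examples are the state integrals of hyperbolic 3-manifolds \cite{DGLZ,DG}, whose expansions are expected to describe the asymptotics of the colored Jones polynomial. Dijkgraaf, Fuji and Manabe \cite{DFM} proposed that these expansions are computed by the topological recursion on the $A$-polynomial curve; see also \cite{GS}. Borot and Eynard \cite{BE} added theta function corrections to this proposal, and tested it to low order on the figure-eight knot and on a punctured torus bundle. A parallel conjecture for Nahm sums, or generating series of quivers, was made in \cite{LNPS} and tested on some rational curves. For the quiver with one vertex it is a theorem of Zhou \cite{Zh}.

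The general theorems on quantum curves, such as \cite{BoE,Iw,EGMO}, start from the recursion and produce an operator that annihilates its wave function (see also the recent work \cite{GZ}). They do not identify this wave function with a prescribed integral. To our knowledge, no all-order result for a general manifold or quiver has been available. This leaves the following question:
\begin{quote}
Does the topological recursion compute the WKB expansion and the Voros coefficients of a hypergeometric integral of arbitrary dimension?
\end{quote}

We answer it for the formal integrals
\begin{equation}\label{eq:intro}
\Psi(p)=\int \exp\frac1\hbar\Big[\sum_{i=1}^N \cL_\hbar(Z_i)+\frac12 Z\cdot QZ-(p+\hbar c)\cdot Z\Big]\,dZ ,
\end{equation}
where $Q$ is a symmetric matrix and $\exp(\cL_\hbar/\hbar)$ is the quantum dilogarithm. The expansion of \eqref{eq:intro} at a critical point $z=(e^{Z_1},\dots,e^{Z_N})$ is the product of a classical factor, a one-loop factor and a series $\varphi(z;\hbar)=1+O(\hbar)$, whose coefficients are rational functions of $z$.

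Let $p$ run over a line $p^0+xe$, where $e$ is a nonzero rational vector. Let $Q=Q_0-f\,ee^{T}$ with $Q_0$ rational; the number $f$ is called the framing. The critical points then form an algebraic curve. A component $\Sigma$ of it, of genus $g$, carries the multivalued functions $x$ and $y=-e\cdot Z$. To $(\Sigma,x,y)$ and the one-loop factor we attach, in \S\ref{sec:theta}, a series $\hT_D=1+O(\hbar)$ for divisors $D$ of degree $g-1$. It is a normalized non-perturbative partition function of the topological recursion.

\begin{thm}[cf.\ Theorem \ref{thm:main}]\label{thm:A}
Let $N$, $Q_0$, $e$ and $c$ be arbitrary. For a generic line $p^0+xe$ and all but finitely many framings, we have
\begin{equation}\label{eq:A}
\frac{\varphi(z;\hbar)}{\varphi(z';\hbar)}=\frac{\hT_{D-z}}{\hT_{D-z'}}\qquad(z,z'\in\Sigma)
\end{equation}
to all orders in $\hbar$. Here $D$ is any non-special effective divisor of degree $g$ that avoids the turning points.
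\end{thm}

If $z$ and $z'$ are points at infinity, the logarithm of the left-hand side is a Voros coefficient, and \eqref{eq:A} is the analogue of the main formula of \cite{IKT1}. The genericity assumption is an explicit transversality condition (Definition \ref{def:transversal}). The main application is the following.

\begin{thm}[cf.\ Theorem \ref{thm:manifold}]\label{thm:B}
Let $M$ be an ideally triangulated one-cusped hyperbolic 3-manifold, and let $\varphi_M$ be its Dimofte--Garoufalidis series on a component $\Sigma$ of the gluing variety.
\begin{itemize}
\item[\rm(i)] Suppose that $\Sigma$ is transversal and that the logarithmic differential of the meridian eigenvalue has only simple zeros and has a pole at each ideal point. Then \eqref{eq:A} holds for $\varphi_M$ on $\Sigma$ itself.
\item[\rm(ii)] Without these assumptions, $\varphi_M(z)/\varphi_M(z')$ is the limit of the right-hand side of \eqref{eq:A} for the curves obtained by generically perturbing the edge equations and the framing.
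\end{itemize}
\end{thm}

The conjecture of \cite{LNPS} is treated in Theorem \ref{thm:quiver}. Three limitations should be stated.
\begin{itemize}
\item We do not prove that $\varphi_M$ is the asymptotic expansion of the colored Jones polynomial. That statement belongs to the volume conjecture.
\item Formula \eqref{eq:A} uses the one-point wave function. It is not literally the formula of \cite{BE}, which uses the square root of a multi-point kernel.
\item Some hypothesis is necessary in (i), since \eqref{eq:A} fails at a node of the critical curve (Remark \ref{rem:node}).
\end{itemize}

The proof has two parts. First we show that the product of any WKB series that is regular at a turning point with the dual wave function of the recursion has no residue there. The residue theorem then expresses the WKB series through the recursion and its polar parts at the remaining singular points (Theorem \ref{thm:reconstruction}). Second we show that for \eqref{eq:intro} there are no such polar parts beyond one loop, although individual Feynman diagrams diverge at infinity.

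Several ideas come from earlier work. Differential equations for wave functions are derived from loop equations in \cite{Iw,EGMO}. Our residue computation is a relative of the Hirota equations studied in \cite{BE,ABDKS}. The vanishing statement in Theorem \ref{thm:reconstruction} (i), which we use as a tool, has the form of the vanishing blowup equations of \cite{SWH,GG,FGZ}. Formal Gaussian integrals were compared with quiver series by means of $q$-difference equations in \cite{GSWZ}.

The paper is organized as follows. In \S\ref{sec:review} we define regular WKB series, recall the topological recursion and introduce the theta series. In \S\ref{sec:rec} we prove the reconstruction theorem. In \S\ref{sec:hyp} we apply it to \eqref{eq:intro}, and then to 3-manifolds and quivers.

\section{Voros coefficients and topological recursion}\label{sec:review}

\subsection{WKB series and Voros coefficients}

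\begin{dfn}
A \emph{spectral curve} consists of a compact connected Riemann surface $\Sigma$ of genus $g$, meromorphic differentials $dx\neq0$ and $dy$, and a finite set $R$ of simple zeros of $dx$ at which $dy$ is holomorphic and nonzero. The points of $R$ are called \emph{turning points}.
\end{dfn}

We write $x,y$ for local primitives. Near $r\in R$ we put $t=x-x(r)=\zeta^2$, and we denote the conjugation $\zeta\mapsto-\zeta$ by $z\mapsto\bar z$. We also write $\bar y(z)=y(\bar z)$. The function $y-\bar y$ has a simple zero at $r$.

\begin{dfn}
A \emph{WKB series} is $\psi=\exp\int\eta$, where
\[
\eta=\hbar^{-1}y\,dx+\eta_+,\qquad \eta_+=\sum_{m\ge0}\hbar^m\eta_m,
\]
and the $\eta_m$ are meromorphic differentials on $\Sigma$ with poles in a fixed finite set. It is \emph{regular} if near each $r\in R$ it satisfies an equation
\begin{equation}\label{eq:ode}
\big(\hbar^2\partial_x^2-\alpha\,\hbar\partial_x+\beta\big)\psi=0,\qquad \alpha,\beta\in\C\{t\}[[\hbar]] .
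\end{equation}
\end{dfn}

The leading coefficients are necessarily $\alpha_0=y+\bar y$ and $\beta_0=y\bar y$. We put $\eta_{\ge1}=\sum_{m\ge1}\hbar^m\eta_m$. The \emph{Voros coefficient} along a path $\gamma$ is $V_\gamma=\int_\gamma\eta_{\ge1}$, provided that the integral exists term by term.

\begin{lem}\label{lem:res}
If $\psi$ is regular, then at each $r\in R$ the form $\eta_0$ has a simple pole with residue $-1/2$, and $\eta_m$ has no residue for $m\ge1$.
\end{lem}

\begin{proof}
The series $S=\eta/dx$ satisfies $\hbar^2(\partial_xS+S^2)-\hbar\alpha S+\beta=0$. The coefficient of $\hbar$ gives
\[
\eta_0=-\frac{dy+(\beta_1-\alpha_1y)\,dx}{y-\bar y},
\]
which proves the first claim. The conjugate $\bar S$ satisfies the same Riccati equation. Subtracting the two equations, we obtain
\[
\eta=\tfrac12(S-\bar S)\,dx+\tfrac1{2\hbar}\alpha\,dx-\tfrac12\,d\log(S-\bar S).
\]
The first term is odd under conjugation, so it has no residue. The second is holomorphic. Since $S-\bar S=\hbar^{-1}(y-\bar y)(1+O(\hbar))$, the positive orders of the third are differentials of meromorphic functions.
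\end{proof}

\subsection{The topological recursion}

Fix loops $A_j,B_j$ $(1\le j\le g)$ that form a symplectic basis and avoid all the special points below. Cut $\Sigma$ along them to obtain a polygon $\Sigma_0$. Paths are taken in $\Sigma_0$ unless otherwise stated. Let $v=(v_j)$ be the normalized holomorphic differentials, $\tau$ the period matrix and $B(z,w)$ the normalized Bergman kernel. Thus $\oint_{A_j}B(w,\cdot)=0$ and $\oint_{B_j}B(w,\cdot)=2\pi i\,v_j(w)$. The form $\omega_{z-o}(w)=\int_o^zB(w,\cdot)$ has residue $1$ at $z$ and $-1$ at $o$, and its $B_j$-period is $2\pi i\int_o^zv_j$.

We use the sign conventions of \cite{IKT1}. Put $W_{0,1}=y\,dx$ and $W_{0,2}=B$. The other correlation functions are defined by
\begin{multline*}
W_{h,k+1}(z_0,z_I)=\sum_{r\in R}\Res_{z=r}\frac{\int_{\bar z}^zB(z_0,\cdot)}{2(y(z)-y(\bar z))\,dx(z)}\\
\times\Big[W_{h-1,k+2}(z,\bar z,z_I)+{\sum}'\,W_{h_1,|I_1|+1}(z,z_{I_1})\,W_{h_2,|I_2|+1}(\bar z,z_{I_2})\Big].
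\end{multline*}
Here $|I|=k$, the sum is over $h_1+h_2=h$ and $I_1\sqcup I_2=I$, and the prime excludes terms containing $W_{0,1}$. Let $\mathcal V$ be the space of differentials with poles only in $R$, no residues and vanishing $A$-periods. We need two standard properties \cite{EO,BEO}.
\begin{itemize}
\item[(P1)] For $2h-2+k>0$, the form $W_{h,k}$ is symmetric and belongs to $\mathcal V^{\otimes k}$.
\item[(P2)] (Loop equations.) For all $h,k\ge0$ and $z_I$ away from $r$, the expressions
\begin{gather*}
\frac1{dx(w)}\big[W_{h,k+1}(w,z_I)+W_{h,k+1}(\bar w,z_I)\big],\\
\frac1{dx(w)^2}\Big[W_{h-1,k+2}(w,\bar w,z_I)+\sum W_{h_1,|I_1|+1}(w,z_{I_1})W_{h_2,|I_2|+1}(\bar w,z_{I_2})\Big]
\end{gather*}
are holomorphic functions of $t(w)$ at $t(w)=0$. Here the sum includes the terms with $W_{0,1}$.
\end{itemize}

Let $\varpi$ be a germ of a holomorphic differential along $R$. For $\chi\in\mathcal V$ put
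\[
\langle\varpi,\chi\rangle=\sum_{r\in R}\Res_{z=r}\Big(\int_r^z\varpi\Big)\chi(z).
\]
The Riemann bilinear relation gives $\langle B(\cdot,w),\chi\rangle=\chi(w)$. Hence $\langle\omega_{z-o},\chi\rangle=\int_o^z\chi$ and $\langle2\pi i\,v_j,\chi\rangle=\oint_{B_j}\chi$. Define
\begin{equation}\label{eq:E}
\cE(\varpi)=\exp\sum_{\substack{h\ge0,\ k\ge1\\2h-2+k>0}}\frac{\hbar^{2h-2+k}}{k!}\big\langle\varpi^{\otimes k},W_{h,k}\big\rangle .
\end{equation}
We allow $\varpi$ to be a power series in $\hbar$. By the variational formula \cite[Theorem 5.1]{EO}, $\log\cE(\varpi)$ is the part of positive order in $\hbar$ of the change of the free energy $\sum_h\hbar^{2h-2}F_h$ under the shift $y\,dx\mapsto y\,dx+\hbar\varpi$. Our proofs use only the definition \eqref{eq:E}.

\subsection{The theta series}\label{sec:theta}

For $u\in\C[[\hbar]]^g$ put
\[
\Theta[\varpi,u]=\sum_{n\in\Z^g}e^{\pi i\,n\cdot\tau n+n\cdot u}\,\cE(\varpi+2\pi i\,n\cdot v).
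\]
Each coefficient in $\hbar$ is a finite combination of derivatives of the Riemann theta function $\theta$, so it converges. The series is $2\pi i$-periodic in each $u_j$. Let $\epsilon_j$ denote the standard basis vectors. Shifting $n$ by $\epsilon_j$ gives
\begin{equation}\label{eq:quasi}
\Theta[\varpi-2\pi i\,v_j,\;u-2\pi i\,\tau\epsilon_j]=e^{-\pi i\tau_{jj}+u_j}\,\Theta[\varpi,u].
\end{equation}

We recall some facts from \cite{Fay}. Fix a non-singular odd characteristic $\delta=(\delta',\delta'')$ and a generic point $o$. Put
\[
\sigma=\sum_j\partial_j\theta[\delta](0)\,v_j,\qquad \vartheta(z,o)=\theta[\delta]\Big(\int_o^zv\Big).
\]
The divisor of $\sigma$ is $2\mathfrak D$ with $\deg\mathfrak D=g-1$, and the divisor of $\vartheta(\cdot,o)$ is $o+\mathfrak D$. The multipliers of $\vartheta(\cdot,o)$ along $A_j$ and $B_j$ are
\begin{equation}\label{eq:mult}
e^{2\pi i\delta_j'}\qquad\text{and}\qquad e^{-\pi i\tau_{jj}-2\pi i\int_o^zv_j-2\pi i\delta_j''}.
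\end{equation}
The prime form is $E(z,o)=\vartheta(z,o)/\sqrt{\sigma(z)\sigma(o)}$. If $g=0$, take a global coordinate $s$ and put $\sigma=ds$, $\vartheta(z,o)=s(z)-s(o)$ and $\mathfrak D=-[s=\infty]$.

Now let $\psi$ be a regular WKB series. Put
\begin{equation}\label{eq:ab}
\xi=\eta_++\tfrac12\,d\log(dx/\sigma),\qquad a_j=\oint_{A_j}\xi+2\pi i\delta_j',\qquad b_j=\oint_{B_j}\xi+2\pi i\delta_j''.
\end{equation}
Let $D$ be a divisor of degree $g-1$ supported in $\Sigma_0\setminus R$. We define $\varpi_D$ to be the series of meromorphic differentials with the following properties:
\begin{itemize}
\item it is holomorphic at $R$, and its $A$-periods are $a_j$;
\item at each point $P\notin R$, with local coordinate $s$, it has the same polar part as
\[
\eta_++\tfrac12\,d\log(dx/ds)-D(P)\,ds/s .
\]
\end{itemize}
The residues of $\eta_++\frac12d\log(dx/ds)$ over all points of $\Sigma$ add up to $g-1$, and by Lemma \ref{lem:res} they vanish at $R$. So the prescribed residues add up to zero, and $\varpi_D$ exists and is unique. Its part of positive order in $\hbar$ does not depend on $D$. We denote that part by $\varpi_{\ge1}$.

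\begin{dfn}
We put
\[
\Theta_D=\Theta\Big[\varpi_D,\ \oint_B\varpi_D-b\Big],\qquad \theta_D=\Theta_D\big|_{\hbar=0},
\]
and $\hT_D=\Theta_D/\theta_D$ when $\theta_D\ne0$.
\end{dfn}

Up to normalization, $\Theta_D$ is the non-perturbative partition function of \cite{EM}. Since $\varpi_{D-z}=\varpi_{D-o}+\omega_{z-o}$, the series $\Theta_{D-z}$, for $\deg D=g$, is a non-perturbative wave function as in \cite{BE}, with its elementary prefactors removed. Its coefficients are holomorphic in $z\in\Sigma_0\setminus R$ and meromorphic at $R$.

\section{Reconstruction of regular WKB series}\label{sec:rec}

\subsection{The reconstruction theorem}

\begin{thm}\label{thm:reconstruction}
Let $\psi$ be a regular WKB series, and let $D$ be an effective divisor supported in $\Sigma_0\setminus R$.
\begin{itemize}
\item[\rm(i)] If $\deg D=g-1$, then $\Theta_D=0$.
\item[\rm(ii)] If $\deg D=g$ and $D$ is non-special, then $\theta_{D-z}$ vanishes only for $z$ in the support of $D$. For $z,z'\in\Sigma_0$ outside $R$ and this support, we have
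\begin{equation}\label{eq:rec}
\exp\int_{z'}^z\big(\eta_{\ge1}-\varpi_{\ge1}\big)=\frac{\hT_{D-z}}{\hT_{D-z'}} .
\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
Consider the Weber equation of \cite{IKT1}, with parameters $\nu_0+\nu_\infty=1$. Here $g=0$, $D=0$ and $\varpi_{\ge1}=0$, and $\varpi_{-z}$ has residues $1,-\nu_0,-\nu_\infty$ at $z,0,\infty$. Formula \eqref{eq:rec} with $z'=0$ and $z=\infty$ reads
\[
V=\log\cE(\nu_0\,\omega_{\infty-0})-\log\cE(-\nu_\infty\,\omega_{\infty-0}).
\]
This is the expression of the Voros coefficient as a difference of free energies given in \cite{IKT1}.
\end{rem}

\subsection{Preparations for the proof}

Fix $r\in R$. For a germ $\varpi$ along $R$ and $z$ near $r$, define the dual wave function
\[
\Phi(z;\varpi)=\frac{\exp\big(-\int_r^z\varpi\big)\,\cE(\varpi-\omega_{z-o})}{E(z,o)\sqrt{dx(z)}} .
\]
Put $\psi_+=\exp\int\eta_+$. By Lemma \ref{lem:res}, both $\psi_+$ and $\Phi$ are $\zeta^{-1/2}$ times a series with meromorphic coefficients. So the coefficients of $\psi_+\Phi$ are meromorphic at $r$.

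\begin{prop}\label{prop:local}
For every $\varpi$ we have $\Res_{z=r}\psi_+(z)\,\Phi(z;\varpi)\,dx(z)=0$.
\end{prop}

By Taylor expansion in $\varpi$, it suffices to prove this for $\varpi$ independent of $\hbar$. In this subsection we identify differentials with functions by dividing them by $dx$, and a prime denotes $d/dt$.

We first derive a differential system for $\Phi$. Let $\ell$ be the linear form $\langle\varpi,\cdot\rangle-\int_o^z$ on $\mathcal V$, and extend it by $\ell(B(w,\cdot))=\varpi(w)-\omega_{z-o}(w)$. Put
\begin{align*}
\cW_1(w)&=\sum_{(h,k)\ne(0,0)}\frac{\hbar^{2h-1+k}}{k!}\,\ell^{\otimes k}W_{h,k+1}(w,\cdot),\\
\cW_2(w,w')&=\sum_{h,k\ge0}\frac{\hbar^{2h+k}}{k!}\,\ell^{\otimes k}W_{h,k+2}(w,w',\cdot).
\end{align*}
Further, put
\[
Y(w)=y(w)+\hbar\cW_1(w),\qquad \Phi_2=e^{-\int y\,dx/\hbar}\,\Phi,\qquad \Phi_1=-Y(\bar z)\,\Phi_2 .
\]

We consider families $F(t;\varpi)$ of meromorphic germs at $t=0$ that depend holomorphically on $\varpi$ in finite-dimensional families. For $|t(w)|>|t|$, let $\partial_w$ denote the derivative with respect to $\varpi$ in the direction $B(\cdot,w)$. We call an operator \emph{tame} if it has the form
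\[
F\longmapsto\frac1{2\pi i}\oint\frac{dt(w)}{t(w)-t}\,L(w)F .
\]
Here the contour is a small circle around $t(w)=0$, and $L(w)$ is a polynomial in $\hbar,\partial_w,\partial_{\bar w}$ whose coefficients do not depend on $z$. The circle and the coefficients may depend on $\varpi$. A tame operator commutes with multiplication by functions of $z$ that do not depend on $\varpi$. If the pole order of $F$ at $t=0$ is at most $j$ for all $\varpi$, then the same is true of its image, because the relevant Laurent coefficients vanish identically in $\varpi$.

\begin{lem}\label{lem:system}
There are tame operators $K_1,K_2$ such that
\[
\hbar\Phi_1'=(\beta_0+\hbar K_2)\Phi_2,\qquad \hbar\Phi_2'=-\Phi_1-(\alpha_0+\hbar K_1)\Phi_2 .
\]
\end{lem}

\begin{proof}
Consider
\[
e_1(w)=Y(w)+Y(\bar w),\qquad e_2(w)=Y(w)Y(\bar w)+\hbar^2\cW_2(w,\bar w).
\]
These are functions of $t(w)$. The form $\ell$ is an integral. Indeed, $\langle\varpi,\cdot\rangle$ is the integral of $\frac1{2\pi i}\int\varpi$ times the argument over small circles around the points of $R$, and this integral gives $\varpi(w)$ on $B(w,\cdot)$ when $w$ is inside a circle. The path of $\int_o^z$ can be chosen to avoid $r$, $w$ and $\bar w$. We may therefore apply $\ell$ to the variables $z_I$ in (P2) and sum over $h$ and $k$. It follows that $e_1$ and $e_2$ are holomorphic at $t(w)=0$. On a disc independent of $z$, their only singularity is a simple pole at $t(w)=t(z)$, which comes from $\omega_{z-o}$.

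We compute their constant terms at this pole in two ways. Put $s=t(w)-t(z)$. We have
\[
\omega_{z-o}(w)=d_w\log\frac{E(w,z)}{E(w,o)},\qquad E(w,z)\sqrt{dx(w)dx(z)}=s+O(s^3).
\]
Comparing with the logarithmic derivative of $\Phi$, we find
\[
Y(w)=-\frac\hbar s-\hbar\frac{\Phi_2'}{\Phi_2}+O(s)\qquad(w\to z).
\]
So the constant term of $e_1$ is $(-\Phi_1-\hbar\Phi_2')/\Phi_2$. The derivative of $\cW_1(w)$ with respect to $z$ at fixed $w$ is $-\cW_2(z,w)$. Hence the total derivative of $Y(\bar z)$ is $\partial_sY(\bar w)|_{s=0}-\hbar\cW_2(z,\bar z)$. The constant term of $e_2$ is therefore
\[
-\hbar\,\partial_sY(\bar w)\big|_{s=0}-\hbar Y(\bar z)\frac{\Phi_2'}{\Phi_2}+\hbar^2\cW_2(z,\bar z)=\hbar\frac{\Phi_1'}{\Phi_2}.
\]

On the other hand, the constant term of $e_i$ is $\frac1{2\pi i}\oint e_i(w)\,dt(w)/(t(w)-t)$, where the circle encloses $t=t(z)$. Put $\kappa(w)=\varpi(w)-\omega_{r-o}(w)$, and treat it as a constant under $\partial_w$ and $\partial_{\bar w}$. Since $\langle B(\cdot,w),\chi\rangle=\chi(w)$, on the circle we have
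\begin{align*}
\cW_1(w)\,\Phi&=\big(\kappa(w)+\partial_w\big)\Phi,\\
\big(\cW_1(w)\cW_1(\bar w)+\cW_2(w,\bar w)\big)\Phi&=\big[(\kappa(w)+\partial_w)(\kappa(\bar w)+\partial_{\bar w})+B(w,\bar w)\big]\Phi .
\end{align*}
At $\hbar=0$ we have $e_1=\alpha_0$ and $e_2=\beta_0$, which are holomorphic in $t(w)$. So the two constant terms, multiplied by $\Phi_2$, have the form $(\alpha_0+\hbar K_1)\Phi_2$ and $(\beta_0+\hbar K_2)\Phi_2$ with tame $K_1,K_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Define $C$, $C_1$ and $K$ by
\[
C=\begin{pmatrix}0&1\\-\beta_0&\alpha_0\end{pmatrix},\qquad C+\hbar C_1=\begin{pmatrix}0&1\\-\beta&\alpha\end{pmatrix},\qquad K=\begin{pmatrix}0&0\\K_2&-K_1\end{pmatrix}.
\]
The exponential factors cancel in the matrix $m=(\psi,\hbar\psi')^T(\Phi_1,\Phi_2)$, so $m$ is a power series in $\hbar$ with coefficients meromorphic in $\zeta$. Put
\[
M(t;\varpi)=m(\zeta)+m(-\zeta)=\sum_{n\ge0}\hbar^nM_n .
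\]
For fixed $n$, the pole order of $M_n$ is bounded independently of $\varpi$, since only finitely many $W_{h,k}$ contribute to it. By \eqref{eq:ode} and Lemma \ref{lem:system},
\begin{equation}\label{eq:M}
\hbar M'=[C,M]+\hbar\,(C_1M+MK),
\end{equation}
where the entries of $K$ act on those of $M$. The residue in the proposition equals $\Res_{t=0}M_{12}\,dt$. So it suffices to prove that every $M_n$ is holomorphic.

Suppose that $M_0,\dots,M_{n-1}$ are holomorphic for all $\varpi$. Then $[C,M_n]$ is holomorphic by \eqref{eq:M}. Put $C_0=C-\alpha_0/2$. This matrix is traceless and $C_0^2=\Delta$, where $\Delta=(y-\bar y)^2/4$ has a simple zero at $t=0$. Write
\[
M_n=X+M^\circ,\qquad X=F+G\,C_0,
\]
where $F,G$ are scalar and the first row of $M^\circ$ is zero. The first row of $[C,M_n]=[C,M^\circ]$ is the second row of $M^\circ$. Hence $M^\circ$ is holomorphic.

Now take the coefficient of $\hbar^{n+1}$ in \eqref{eq:M}, and apply $\tr(\cdot)$ and $\tr(C_0\,\cdot)$ to it. Both operations annihilate $[C,M_{n+1}]$. Let $C_1^{0},K^{0}$ be the values of $C_1,K$ at $\hbar=0$. Since $C_0X=XC_0=\Delta G+FC_0$, we obtain, modulo holomorphic functions,
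\begin{align}
2F'&\equiv\tr\big(C_1^0X+XK^0\big),\label{eq:F}\\
2\Delta G'+\Delta'G&\equiv\tr\big(C_1^0(\Delta G+FC_0)+(\Delta G+FC_0)K^0\big).\label{eq:G}
\end{align}
Let $j\ge0$ and $k\ge0$ be the maxima over all $\varpi$ of the pole orders of $F$ and $G$.

If $j\ge1$, then \eqref{eq:F} and tameness give $j+1\le\max(j,k)$, so $k>j$. If $k\ge1$, then the coefficient of $t^{-k}$ on the left-hand side of \eqref{eq:G} is $(1-2k)\Delta'(0)$ times that of $G$. It is nonzero for some $\varpi$. The right-hand side has pole order at most $\max(j,k-1)$, so $j\ge k$. These two implications force $j=k=0$. Thus $M_n$ is holomorphic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reconstruction}}

Let $D'$ be any divisor of degree $g-2$ supported in $\Sigma_0\setminus R$. Put $\varpi=\varpi_{D'+o}$ and $u=\oint_B\varpi-b$. Then
\[
\Theta_{D'+z}=\Theta\Big[\varpi-\omega_{z-o},\ u-2\pi i\int_o^zv\Big].
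\]
Consider
\[
\Xi(z)=\exp\Big(\int^z(\xi-\varpi)\Big)\,\frac{\sigma(z)}{\vartheta(z,o)}\,\Theta_{D'+z}.
\]
By the definition of $\varpi$ and Lemma \ref{lem:res}, the form $(\xi-\varpi)|_{\hbar=0}$ has only simple poles, and its residue divisor is $D'+o-\mathfrak D$. The remaining part $\eta_{\ge1}-\varpi_{\ge1}$ has poles only in $R$ and no residues. Therefore
\begin{equation}\label{eq:Xi}
\Xi(z)=\rho(z)\,\Gamma(z)\,\Theta_{D'+z},\qquad \Gamma(z)=\exp\int^z(\eta_{\ge1}-\varpi_{\ge1}),
\end{equation}
where $\rho$ is a meromorphic differential on $\Sigma_0$ that does not depend on $\hbar$ and has divisor $D'$.

We check that $\Xi$ is single-valued on $\Sigma$. By \eqref{eq:quasi} and \eqref{eq:mult}, the multipliers of $\Theta_{D'+z}/\vartheta(z,o)$ along $A_j$ and $B_j$ are $e^{-2\pi i\delta_j'}$ and $e^{u_j+2\pi i\delta_j''}$. By \eqref{eq:ab}, those of the exponential factor are $e^{-2\pi i\delta_j'}$ and $e^{-u_j-2\pi i\delta_j''}$. Both products equal $1$, since $2\delta'_j\in\Z$.

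Near $r\in R$, the term of $\Xi$ with index $n\in\Z^g$ is a constant multiple of $\psi_+(z)\,\Phi(z;\varpi+2\pi i\,n\cdot v)\,dx$. The sum over $n$ converges uniformly on a small circle around $r$, in each order of $\hbar$. So $\Xi$ has no residue at $r$, by Proposition \ref{prop:local}. The residue theorem now gives
\begin{equation}\label{eq:reciprocity}
\sum_{P:\ D'(P)<0}\Res_{z=P}\rho(z)\,\Gamma(z)\,\Theta_{D'+z}=0 .
\end{equation}

(i) Take $D'=D-z_1$ with a generic point $z_1$. Then \eqref{eq:reciprocity} says that $\Gamma(z_1)\Theta_D\Res_{z_1}\rho=0$. Hence $\Theta_D=0$.

(ii) For a divisor $D_1$ of degree $g-1$ we have $\theta_{D_1}=\theta(\text{const}-\mathcal A(D_1))$, where $\mathcal A$ is the Abel map. By (i) this vanishes for all effective $D_1$. Since the theta divisor is not invariant under any nonzero translation, the constant is the Riemann constant. Riemann's vanishing theorem then gives the first assertion.

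Next take $D'=D-z-z'$ with generic $z,z'$. Then \eqref{eq:reciprocity} becomes
\[
\Gamma(z)\,\Theta_{D-z'}\Res_z\rho=-\Gamma(z')\,\Theta_{D-z}\Res_{z'}\rho .
\]
Dividing this identity by its value at $\hbar=0$, we obtain $\Gamma(z)\hT_{D-z'}=\Gamma(z')\hT_{D-z}$. This is \eqref{eq:rec} for generic $z,z'$, and the general case follows by continuity. \qed

\section{Hypergeometric integrals and their spectral curves}\label{sec:hyp}

\subsection{The formal integral}

Let $B_n(X)$ be the Bernoulli polynomials, and put
\[
\cL_\hbar(Z)=\sum_{n\ge0}\frac{B_n(1/2)}{n!}\,\hbar^n\Li_{2-n}(e^{-Z})=\frac{\hbar\partial_Z}{2\sinh(\hbar\partial_Z/2)}\Li_2(e^{-Z}).
\]
This series satisfies
\begin{equation}\label{eq:Lshift}
\cL_\hbar(Z+\hbar)-\cL_\hbar(Z)=\hbar\log(1-e^{-Z-\hbar/2}).
\end{equation}
Let $Q$ be a complex symmetric $N\times N$ matrix and $c\in\C^N$. Denote the expression in brackets in \eqref{eq:intro} by $\cS_\hbar(Z;p)$. Write
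\[
z_i=e^{Z_i},\qquad z_i''=1-z_i^{-1},\qquad Z_i''=\log z_i'' .
\]
The critical point equation and the Hessian of $\cS_0$ are
\begin{equation}\label{eq:crit}
p=QZ+Z'',\qquad H=Q+\diag\Big(\frac1{z_i-1}\Big).
\end{equation}
We regard $p$ as a multivalued function on $L=(\mathbb P^1\setminus\{0,1,\infty\})^N$. Where $\det H\ne0$, the $p_i$ are local coordinates on $L$. There we define $\Psi$ as the stationary phase expansion of \eqref{eq:intro}, with the constant prefactor omitted:
\begin{align*}
\Psi&=e^{\cS_0(Z;p)/\hbar}\,e^{-c\cdot Z}(\det H)^{-1/2}\,\varphi(z;\hbar),\\
\varphi&=e^{-\frac\hbar2\partial_w\cdot H^{-1}\partial_w}\exp\Big(\frac{\cS_\hbar(Z+w;p)-\cS_0(Z;p)-\frac12w\cdot Hw}{\hbar}+c\cdot Z\Big)\Big|_{w=0}.
\end{align*}
The coefficients of $\varphi=1+O(\hbar)$ are polynomials in $c$, in the entries of $H^{-1}$ and in the rational functions $\Li_{-k}(z_i^{-1})$, $k\ge0$. In particular they are rational in $z$ and $Q$.

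We use two standard rules for stationary phase expansions \cite[\S7.7]{Ho}. They can be differentiated with respect to parameters under the integral sign, and the expansion of a total derivative is zero. In particular they are invariant under translations $Z\mapsto Z+\hbar\mathsf v$ with $\mathsf v\in\C^N$.

\begin{lem}\label{lem:difference}
Let $q_i=Q\epsilon_i$. For $i=1,\dots,N$ we have
\begin{equation}\label{eq:difference}
\Psi(p)-e^{-\hbar/2}\,\Psi(p+\hbar\epsilon_i)=e^{p_i+\hbar(c_i+Q_{ii}/2)}\,\Psi(p+\hbar q_i).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:Lshift}, the translation $Z\mapsto Z+\hbar\epsilon_i$ multiplies the integrand by
\[
(1-e^{-Z_i-\hbar/2})\exp\big(q_i\cdot Z+\hbar Q_{ii}/2-p_i-\hbar c_i\big).
\]
Inserting $e^{-\mathsf v\cdot Z}$ into the integral shifts $p$ by $\hbar\mathsf v$. Use translation invariance, and then replace $p$ by $p+\hbar q_i$.
\end{proof}

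\subsection{Behavior at infinity}

Compactify $L$ to $\overline L=(\mathbb P^1)^N$. The forms $dZ_i$ and $dZ_i''$ generate the bundle of logarithmic 1-forms on $\overline L$, which has rank $N$. We call a point of $\overline L$ \emph{nondegenerate} if $dp_1,\dots,dp_N$ form a basis of the fiber of this bundle. For a point of $L$ this means $\det H\neq0$.

The vertices $\Li_{-k}(z_i^{-1})$ have poles at $z_i=1$, and so do individual Feynman diagrams. The next proposition shows that these poles cancel in the sum.

\begin{prop}\label{prop:infinity}
The coefficients of $\varphi$ are holomorphic at every nondegenerate point of $\overline L$.
\end{prop}

\begin{proof}
Near such a point the vector fields $\partial/\partial p_j$ are holomorphic and logarithmic. They preserve holomorphic functions, and their pairing with a logarithmic form is holomorphic. In particular, all $p$-derivatives of $Z$ of positive order are holomorphic.

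Write $\log\Psi=\sum_{m\ge-1}\hbar^mT_m$, so that $\partial T_{-1}/\partial p=-Z$. We show by induction on $m\ge0$ that $dT_m$ is a holomorphic logarithmic form. For $\mathsf v\in\C^N$ put $\partial_{\mathsf v}=\mathsf v\cdot\partial/\partial p$. Taylor's formula gives
\[
\frac{\Psi(p+\hbar\mathsf v)}{\Psi(p)}=e^{-\mathsf v\cdot Z}\Big(1+\sum_{m\ge0}\hbar^{m+1}\big(\partial_{\mathsf v}T_m+U_{\mathsf v,m}\big)\Big),
\]
where $U_{\mathsf v,m}$ is a polynomial in the $p$-derivatives of positive order of $Z,T_0,\dots,T_{m-1}$. Divide \eqref{eq:difference} by $\Psi$ and use $e^{p_i-q_i\cdot Z}=1-z_i^{-1}$. The coefficient of $\hbar^{m+1}$ gives
\[
z_i^{-1}\,\partial_{\epsilon_i}T_m+(1-z_i^{-1})\,\partial_{q_i}T_m=z_i^{-1}U_i+(1-z_i^{-1})\,\widetilde U_i ,
\]
where $U_i$ and $\widetilde U_i$ are holomorphic by the induction hypothesis. By \eqref{eq:crit} we have $\partial/\partial Z_i=\partial_{q_i}+(z_i-1)^{-1}\partial_{\epsilon_i}$, and $dZ_i''=dZ_i/(z_i-1)$. Hence
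\[
dT_m=\sum_i\big(U_i\,dZ_i''+\widetilde U_i\,dZ_i\big).
\]
This completes the induction.

For $m\ge1$, the function $T_m$ is the coefficient of $\hbar^m$ in $\log\varphi$, so it is rational. If it had a pole along a divisor, its differential would have a pole of order at least two along that divisor and could not be logarithmic. Thus $T_m$ is holomorphic.
\end{proof}

\subsection{The spectral curve}

From now on let $Q_0$ be a rational symmetric matrix, $e\in\mathbb Q^N\setminus\{0\}$, $f\in\C$ and $Q=Q_0-f\,ee^T$. Choose linearly independent vectors $\mathsf b_1,\dots,\mathsf b_{N-1}\in\Z^N$ such that $\mathsf b_j\cdot e=0$ and $Q_0\mathsf b_j\in\Z^N$. Define
\[
\mu=(\mu_j):L\to(\C^*)^{N-1},\qquad \mu_j=z^{Q_0\mathsf b_j}\,(z'')^{\mathsf b_j}.
\]
Then $d\log\mu_j=\mathsf b_j\cdot dp$, and $\mu$ does not depend on $f$. The map $\mu$ is dominant, since $\det H\ne0$ near $z=(1,\dots,1)$.

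A \emph{leaf} is the normalization $\Sigma$ of the closure in $\overline L$ of a one-dimensional irreducible component of a fiber of $\mu$. Its points over $\overline L\setminus L$ are called \emph{punctures}. On a leaf, $dp$ is proportional to $e$. We define $x$ and $y$ by
\[
dp=e\,dx,\qquad y=-e\cdot Z .
\]
The forms $dx$ and $dy$ have at most simple poles, located at the punctures. Let $x_0$ be the function $x$ for $f=0$. Then $dx=dx_0+f\,dy$.

\begin{dfn}\label{def:transversal}
A leaf is \emph{transversal} if the logarithmic forms $d\log\mu_1,\dots,d\log\mu_{N-1}$ are linearly independent at the image in $\overline L$ of each of its points, including the punctures. The framing is \emph{simple} if $dx$ has a pole at each puncture and has only simple zeros.
\end{dfn}

\begin{lem}\label{lem:generic}
\begin{itemize}
\item[\rm(i)] Outside a proper algebraic subset of $(\C^*)^{N-1}$, every component of every fiber of $\mu$ gives a transversal leaf.
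\item[\rm(ii)] On a transversal leaf, $dx$ and $dy$ have no common zero as logarithmic forms. The image of a point is nondegenerate if and only if the logarithmic form $dx$ does not vanish at that point.
\item[\rm(iii)] On a transversal leaf, all but finitely many framings are simple.
\end{itemize}
\end{lem}

\begin{proof}
(i) Near $z_i=0,1,\infty$ use the local coordinate $w_i=z_i$, $z_i''$, $z_i^{-1}$ respectively. Up to factors $1+O(w_i)$, the pair $(z_i,z_i'')$ is then
\[
(w_i,-w_i^{-1}),\qquad(1,w_i),\qquad(w_i^{-1},1).
\]
Consider one of the $4^N$ strata of $\overline L$, and let $I$ be the set of indices $i$ for which $z_i\in\{0,1,\infty\}$ on it. Substituting the monomials above into $\mu$ for $i\in I$ gives a morphism
\[
\mu^{\rm in}:(\C^*)^I\times(\mathbb P^1\setminus\{0,1,\infty\})^{I^c}\to(\C^*)^{N-1}.
\]
In the frame $(d\log w_I,dz_{I^c})$, the forms $d\log\mu^{\rm in}_j$ at $(w_I,z_{I^c})$ coincide with the forms $d\log\mu_j$ at the point $(0,z_{I^c})$ of the stratum.

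Suppose that a leaf in $\mu^{-1}(\lambda)$ has a point over $(0,z_{I^c})$. Let $w_I$ be the leading coefficients of the expansions of the $w_i$, $i\in I$, at this point. Then $\mu^{\rm in}(w_I,z_{I^c})=\lambda$. So all leaves in $\mu^{-1}(\lambda)$ are transversal if $\lambda$ is a regular value of each of the finitely many maps $\mu^{\rm in}$. By generic smoothness this holds outside a proper algebraic subset.

(ii) Let $s$ be a local coordinate at a point of $\Sigma$. Let $X$ be the image, in the logarithmic tangent space of $\overline L$, of $s\partial_s$ at a puncture and of $\partial_s$ at any other point. At a puncture $X\neq0$, because some $w_i$ vanishes there. At other points $X\ne0$, because the fiber is smooth. By transversality, $X$ spans the common kernel of the forms $\mathsf b_j\cdot dp$. Since $dp(X)=e\,dx(X)$, the second assertion follows.

Suppose that $dx(X)=dy(X)=0$. Then $dp(X)=0$, and the vector $\mathsf v=dZ(X)$ is orthogonal to $e$. The identity $\sum_idZ_i\wedge dp_i=0$ holds on $L$, and hence for logarithmic forms on $\overline L$. Contracting it with $X$ gives $\mathsf v\cdot dp=0$. Since $\mathsf v$ is a linear combination of the $\mathsf b_j$, transversality implies $\mathsf v=0$. Then also $dZ''(X)=dp(X)-Q\mathsf v=0$. Hence $X=0$, a contradiction.

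(iii) If $dy\equiv0$, then by (ii) the logarithmic form $dx$ has no zeros. Otherwise, by (ii), its zero divisor is the fiber over $f$ of the meromorphic function $-dx_0/dy$. It suffices to exclude the critical values of this function and its values at the punctures.
\end{proof}

\subsection{The main theorem}

Let $\Sigma$ be a transversal leaf with a simple framing, and let $R$ be the set of zeros of $dx$. By Lemma \ref{lem:generic} (ii) this is a spectral curve. The restriction of $\Psi$ to $\Sigma$ is a WKB series with
\begin{equation}\label{eq:eta}
\eta_0=-c\cdot dZ-\tfrac12\,d\log\det H,\qquad \eta_{\ge1}=d\log\varphi .
\end{equation}

\begin{lem}\label{lem:regular}
This WKB series is regular.
\end{lem}

\begin{proof}
Let $r\in R$. Near $r$ we have $p=p^0+xe$ on $\Sigma$. Consider $\cS_\hbar$ as a function of the independent variables $(Z,x)$. By transversality, the functions $\partial\cS_0/\partial Z_i$ generate the ideal of the smooth curve $\Sigma$ at $r$. The function $y-y(r)$ is a local coordinate on $\Sigma$, and $t=x-x(r)$ has a double zero. So the local ring of $\Sigma$ is a free $\C\{t\}$-module with basis $1,y$. Every holomorphic germ in $(Z,x)$ can therefore be written as
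\[
F_1(t)+F_2(t)\,y+\sum_iG_i\,\frac{\partial\cS_0}{\partial Z_i}.
\]
Applying this division order by order in $\hbar$, we find $\alpha,\beta\in\C\{t\}[[\hbar]]$ and series $G_i$ with holomorphic coefficients such that
\[
y^2-\alpha y+\beta=\sum_i\Big(\frac{\partial\cS_\hbar}{\partial Z_i}+\hbar\frac{\partial}{\partial Z_i}\Big)G_i .
\]
The right-hand side times $e^{\cS_\hbar/\hbar}$ is a total derivative. The operator $\hbar\partial_x$ acts on the integrand as multiplication by $y$. Hence $\Psi$ satisfies \eqref{eq:ode} at both critical points near $r$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Sigma$ be a transversal leaf of genus $g$ with a simple framing. Then $\varpi_D$, $a$ and $b$ do not depend on $\hbar$. They are determined by
\[
\xi=-c\cdot dZ+\frac12\,d\log\frac{dx}{\sigma\det H}.
\]
The form $\varpi_D$ has only simple poles. Its residue at $P$ is $m_P-D(P)$, where
\[
m_P=-\Res_P\,(c\cdot dZ)+\frac12\ord_P\frac{dx}{\det H}
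\]
is zero unless $P$ is a puncture.

For every non-special effective divisor $D$ of degree $g$ in $\Sigma_0\setminus R$, and all $z,z'\in\Sigma_0$ outside $R$ and the support of $D$, we have
\[
\frac{\varphi(z;\hbar)}{\varphi(z';\hbar)}=\frac{\hT_{D-z}}{\hT_{D-z'}} .
\]
In particular, the Voros coefficient along a path from a puncture $P'$ to a puncture $P$, both outside the support of $D$, is
\[
V=\log\hT_{D-P}-\log\hT_{D-P'} .
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:generic} (ii), every point of $\Sigma\setminus R$ has a nondegenerate image in $\overline L$. By Proposition \ref{prop:infinity}, the coefficients of $\log\varphi$ are therefore meromorphic functions on $\Sigma$ with poles only in $R$. So $\eta_{\ge1}=d\log\varphi$ has no periods and no poles outside $R$. It follows that $\varpi_{\ge1}=0$ and that $a,b$ do not depend on $\hbar$. The formulas for $\xi$ and $m_P$ follow from \eqref{eq:eta}. Now apply Lemma \ref{lem:regular} and Theorem \ref{thm:reconstruction} (ii).
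\end{proof}

Together with Lemma \ref{lem:generic} (i) and (iii), this proves Theorem \ref{thm:A}.

\begin{rem}
The theorem determines $\varphi$ on a leaf up to a factor that depends only on $\hbar$. This factor can also be recovered. Put $\one=(1,\dots,1)$. Suppose that $Q_0$ and $Q$ are invertible, and take $e=Q_0\one$. The functions $\exp(-(Q_0^{-1}p)_i)$, computed with $f=0$, are local coordinates at the corner $z=(\infty,\dots,\infty)$. In these coordinates the leaves are lines through the corner. At the corner the integral is Gaussian, and $\varphi=\exp(-\frac\hbar2c\cdot Q^{-1}c)$. So Theorem \ref{thm:main} gives $\varphi$ itself at generic points near the corner. This determines $\varphi$ for all $z$ and $Q$, since its coefficients are rational in both.
\end{rem}

\begin{rem}\label{rem:node}
Transversality cannot simply be omitted. Suppose that a fiber of $\mu$ has an ordinary node in $L$, and that $dx\ne0$ on both branches. At the node, $\cS_0$ has a critical point of Milnor number two. So $H$ has a one-dimensional kernel $\C\mathsf k$, and $(\mathsf k\cdot\partial_Z)^3\cS_0\ne0$.

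In the coefficient of $\hbar$ in $\varphi$, the two diagrams with three propagators contribute a nonzero multiple of $((\mathsf k\cdot\partial_Z)^3\cS_0)^2/(\det H)^3$ to leading order. All other diagrams have at most two propagators. So this coefficient has a pole at a point that is not a turning point, and \eqref{eq:A} with $\varpi_{\ge1}=0$ is false. Theorem \ref{thm:reconstruction} still applies to such a leaf, with these additional polar parts included in $\varpi_{\ge1}$.
\end{rem}

\subsection{Hyperbolic 3-manifolds}

We recall the setting of \cite{NZ,DG}. Let $M$ be a one-cusped hyperbolic 3-manifold with an ideal triangulation by $N$ tetrahedra, whose shapes are $z_1,\dots,z_N$. After one redundant edge equation is dropped, the edge equations and the meridian equation take the form
\[
\prod_iz_i^{\mathbf A_{ji}}(z_i'')^{\mathbf B_{ji}}=\begin{cases}(-1)^{\nu_j}&(j<N),\\(-1)^{\nu_N}\,\mathfrak m^2&(j=N).\end{cases}
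\]
Here $\mathfrak m$ is the meridian eigenvalue, and $\mathbf A,\mathbf B$ are integer matrices with $\mathbf A\mathbf B^T$ symmetric. The shape parameter of each tetrahedron can be chosen so that $\det\mathbf B\ne0$ \cite{DG}. Put
\[
Q_0=\mathbf B^{-1}\mathbf A,\qquad e=\mathbf B^{-1}\epsilon_N,\qquad f=0,
\]
and let $\mathsf b_j$ be the first $N-1$ rows of $\mathbf B$. Then the $\mu_j$ are the edge monomials, the gluing variety is a fiber of $\mu$, and $dx=d\log\mathfrak m^2$. By the Neumann--Zagier relations, $dy$ differs from $\pm d\log\mathfrak l$ by a constant multiple of $dx$, where $\mathfrak l$ is the longitude eigenvalue. Adding a multiple of $x$ to $y$ does not change the $W_{h,k}$ with $2h-2+k>0$. Thus $(\Sigma,x,y)$ is the spectral curve given by the parametrization of the $A$-polynomial curve by the gluing variety.

The Dimofte--Garoufalidis series $\varphi_M$ is the part beyond one loop of the expansion of the state integral in \cite{DG}. After the translation $Z\mapsto Z+\frac\hbar2\one$, that integral has the form \eqref{eq:intro}, with a vector $c$ determined by the gluing data. So $\varphi_M=\varphi$ up to a factor that depends only on $\hbar$, and this factor cancels in ratios. The value of $\varphi_M$ at the complete structure is a topological invariant \cite{GSW}.

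\begin{thm}\label{thm:manifold}
Let $\Sigma$ be a leaf of the gluing variety. Let $z,z'\in\Sigma$ be points over $L$ with $\det H\ne0$, so that $\varphi_M$ is defined at both.
\begin{itemize}
\item[\rm(i)] If $\Sigma$ is transversal and the framing $f=0$ is simple, then
\[
\varphi_M(z)/\varphi_M(z')=\hT_{D-z}/\hT_{D-z'}
\]
for $D$ as in Theorem \ref{thm:main}.
\item[\rm(ii)] In all cases there are transversal leaves $\Sigma_n$, simple framings $f_n\to0$ and points $z_n,z_n'\in\Sigma_n$ tending to $z,z'$. For any such sequence, and any divisors $D_n$ as in Theorem \ref{thm:main}, we have in each order of $\hbar$
\[
\frac{\varphi_M(z)}{\varphi_M(z')}=\lim_{n\to\infty}\frac{\hT^{\,\Sigma_n}_{D_n-z_n}}{\hT^{\,\Sigma_n}_{D_n-z_n'}} .
\]
\end{itemize}
\end{thm}

\begin{proof}
Part (i) is Theorem \ref{thm:main}. For (ii), join $z$ to $z'$ by a path in $\Sigma$ that avoids the punctures and the finitely many zeros of $\det H$. Along this path $dp$ is invertible, so $\mu$ is a submersion. Hence the path can be deformed into every nearby fiber of $\mu$. For a generic nearby fiber, which is smooth, the deformed path lies on a single transversal leaf, by Lemma \ref{lem:generic} (i). Let $z_n,z_n'$ be its endpoints, and choose a small $f_n$ by Lemma \ref{lem:generic} (iii).

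For any such sequence, Theorem \ref{thm:main} identifies the $n$-th quotient with $\varphi(z_n)/\varphi(z_n')$ for the matrix $Q_0-f_n\,ee^T$. The coefficients of $\varphi$ are continuous in $(z,Q)$ where $\det H\ne0$. The claim follows.
\end{proof}

The hypotheses of (i) can be checked from the gluing equations. For example, the figure-eight knot has the edge equation
\[
\mu=z_1(1-z_1)\,z_2(1-z_2)=1 .
\]
The logarithmic form $d\log\mu$ vanishes only at $(\frac12,\frac12)$, where $\mu=\frac1{16}$. So the leaf is transversal. The function $\mathfrak m^2=z_2(1-z_1)$ has degree two on it, with a simple zero or pole at each of the four punctures. So the framing $f=0$ is simple.

\subsection{Quiver generating series}

Let $Q$ be a symmetric integer matrix. The associated Nahm sum is
\[
\mathsf P(X_1,\dots,X_N;q)=\sum_{d\in\Z_{\ge0}^N}(-q^{1/2})^{d\cdot Qd}\prod_i\frac{X_i^{d_i}}{(q;q)_{d_i}} .
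\]
When $Q$ has nonnegative entries, this is the motivic generating series of the symmetric quiver with adjacency matrix $Q$. We put $q=e^\hbar$ and regard $\mathsf P$ as an element of $\C((\hbar))[[X_1,\dots,X_N]]$. Take
\[
e=\one,\qquad c=-\tfrac12Q\one,\qquad X_i=(-1)^{Q_{ii}}e^{p_i}.
\]
The $X_i$ are local coordinates on $\overline L$ at the nondegenerate corner $z=\one$. A line $X_i=\lambda_iX$, with $\lambda\in(\C^*)^N$, is a branch of a leaf $\Sigma$ at a puncture $P_0$. The image of $\Sigma$ under $(X,e^y)$ is a component of the quiver $A$-polynomial curve of \cite{LNPS}.

\begin{thm}\label{thm:quiver}
Let $Q_0$ be any symmetric integer matrix, and let $\lambda$ be generic. Let $Q=Q_0-f\,\one\one^T$, where $f\in\Z$ lies outside a finite set. Then the part of positive order in $\hbar$ of $\log\mathsf P(\lambda_1X,\dots,\lambda_NX;e^\hbar)$ is the Taylor expansion at $z=P_0$ of
\[
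\log\hT_{D-z}-\log\hT_{D-P_0}.
\]
Here $D$ is as in Theorem \ref{thm:main} and does not contain $P_0$.
\end{thm}

\begin{proof}
Put $\widetilde\Psi=e^{-\frac12\sum_ip_i}\,\Psi$. We claim that the coefficients of $\log\widetilde\Psi$ are holomorphic at the corner. In order $\hbar^{-1}$ this holds because $\partial T_{-1}/\partial p=-Z$ vanishes there. In order $\hbar^0$ it holds because $\det H\cdot\prod_ie^{p_i}$ is a unit there. In positive orders it is Proposition \ref{prop:infinity}.

After dividing by its value at the corner, $\widetilde\Psi$ is therefore an element of $\C((\hbar))[[X_1,\dots,X_N]]$ with constant term $1$. With our choice of $c$, equation \eqref{eq:difference} becomes
\[
\widetilde\Psi(X)-\widetilde\Psi(X_1,\dots,qX_i,\dots,X_N)=(-q^{1/2})^{Q_{ii}}X_i\,\widetilde\Psi(q^{Q_{i1}}X_1,\dots,q^{Q_{iN}}X_N).
\]
These equations determine a power series from its constant term, and $\mathsf P$ satisfies them. Hence the part of positive order of $\log\mathsf P$ is $\log\varphi(z)-\log\varphi(\one)$.

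The ratios $\lambda_i/\lambda_j$ determine the value of $\mu$ on $\Sigma$. So for generic $\lambda$, Lemma \ref{lem:generic} shows that $\Sigma$ is transversal and that all but finitely many framings are simple. Now apply Theorem \ref{thm:main}.
\end{proof}

If $\Sigma$ is rational, then $D=0$ and the theta series has a single term. In that case $\hT_{-z}$ is the part of positive order of the perturbative wave function with integration divisor $[z]+\sum_Pm_P[P]$, in the sense of \cite{BoE,IKT1}. This is the form of the statement tested in \cite{LNPS}. In positive genus, Theorem \ref{thm:quiver} supplies the theta function corrections.

\end{document}
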